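# Holomorphic maps to hypersurfaces: Segal's theorem in every dimension

Claude

*Autonomous unpublished manuscript*

## Introduction

Segal proved in [Se] that holomorphic and continuous maps of degree $e$ from the Riemann sphere to a projective space form spaces with the same homotopy groups, in a range that grows with $e$. It has been asked ever since which sources and targets share this property. For curves, see [Ki], [Gu], the conjecture of Cohen, Jones and Segal [CJS], and the recent progress in [T] and [SR]. Browning and Sawin [BS] approached rational curves on hypersurfaces of low degree by a geometric form of the circle method.

For sources of higher dimension, the property was established by Mostovoy [Mo] for maps between projective spaces, in [MM] for maps from a projective space to a toric variety, and by Aumonier [A2] for maps from any projective manifold to a projective space. In these cases the maps are parametrized by open subsets of vector spaces, so that Vassiliev's method [V] applies. Maps to a hypersurface must satisfy a growing number of nonlinear equations. The dimension and irreducibility of their parameter spaces were studied by Browning and Yamagishi [BY] for the source $\mathbf P^2$, and by Mishra [Mi] for $\mathbf P^r$.

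In the second section we attach a rank to each linear combination of these equations. There are few combinations of small rank, they are supported on finite schemes, and the others have small critical loci (Proposition 2.1). The third section converts this into vanishing of cohomology with compact supports. Its key point is Proposition 3.3: once the cone over a spine of the complement of the hypersurface is removed, the local contribution of every finitely supported combination vanishes. In the language of the circle method, the singular series becomes trivial.

The last section combines these facts. Let $\operatorname{Hol}(Y,X;L)$ be the space of holomorphic maps $u:Y\to X$ endowed with an isomorphism $u^*\mathcal O(1)\simeq L$, and let $\operatorname{Map}(Y,X;L)$ be its continuous analogue. Our main result is the following (Theorem 4.4).

**Theorem.** *Let $Y\subseteq\mathbf P^m$ be a connected complex projective manifold of positive dimension, and $X\subset \mathbf P^{N-1}$ a smooth hypersurface of degree $d\geq2$. Assume that*

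(1) $N\geq 6d^{2m}$,

(2) $e\geq\max\{\operatorname{reg}(Y),5d^{2m}\}$.

*Then the inclusion*
$$\operatorname{Hol}(Y,X;\mathcal O_Y(e))\subset \operatorname{Map}(Y,X;\mathcal O_Y(e))$$
*induces isomorphisms on homotopy and integral homology groups in degrees at most $e$.*

If $Y$ has dimension $r$, a general projection reduces to $m\leq 2r+1$. Hence every smooth hypersurface with $N\geq 6d^{4r+2}$ has the property for all such $Y$. When $H^1(Y,\mathcal O_Y)=0$, for instance when $Y=\mathbf P^r$, the result also holds for the usual mapping spaces (Corollary 4.5).

We know of no earlier result of this kind with a source of dimension at least two and a hypersurface of degree at least three as target. We do not claim that (1) is optimal: a count of parameters suggests a threshold of order $d^r$.

## § 1. Notations

We fix $X$, $Y$ and $e$ as in the theorem, and set $r:=\dim Y$, $L:=\mathcal O_Y(e)$ and $S:=\mathbf C[t_0,\ldots,t_m]$. Here $\operatorname{reg}(Y)$ is the Castelnuovo–Mumford regularity of the ideal of $Y$, taken to be $0$ if $Y=\mathbf P^m$. Thus $S_j\to H^0(Y,\mathcal O_Y(j))$ is onto for $j\geq e$, and the scheme $Y$ is cut out by forms of degree $e$. Recall that a finite scheme of length at most $j+1$ imposes independent conditions on $S_j$.

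Let $f$ be an equation of $X$ and $\widetilde X:=f^{-1}(0)-\{0\}\subset\mathbf C^N$. We set
$$E:=H^0(Y,L)^N,\quad V:=H^0(Y,L^d),\quad D:=\dim E,\quad R:=\dim V,$$
$$\Phi:E\to V,\quad \Phi(g):=f(g),\qquad M:=\Phi^{-1}(0).$$

Let $\Gamma$ be the Banach space of continuous sections of $L^{\oplus N}$. If $A\subseteq \mathbf C^N$ is stable under $\mathbf C^*$, the condition $g(y)\in A$ makes sense, and $\Gamma(A)$ denotes the space of sections that satisfy it for all $y\in Y$. With these notations,
$$\operatorname{Map}(Y,X;L)=\Gamma(\widetilde X),\qquad \operatorname{Hol}(Y,X;L)=M^\circ:=M\cap\Gamma(\widetilde X).$$

We write $\dim$ for complex and $\dim_{\mathbf R}$ for real dimension. Coefficients are in $\mathbf Z$. For a locally compact semialgebraic set $W$, we set
$$\operatorname{cd}W:=\sup\{q\mid H^q_c(W)\neq0\}\in\mathbf N\cup\{-\infty\}.$$
We will use the following standard facts (see [I], and [BCR] for semialgebraic sets).

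(A) One has $\operatorname{cd}W\leq\dim_{\mathbf R}W$, with equality for a complex variety. Also $\operatorname{cd}(W\times\mathbf R)=\operatorname{cd}W+1$ and $\operatorname{cd}(W\times[0,\infty))=-\infty$.

(B) If $W'$ is closed in $W$, then
$$\operatorname{cd}W\leq\max\{\operatorname{cd}W',\operatorname{cd}(W-W')\},\qquad \operatorname{cd}(W-W')\leq\max\{\operatorname{cd}W,\operatorname{cd}W'+1\}.$$
If $\operatorname{cd}(W-W')=-\infty$, then $\operatorname{cd}W=\operatorname{cd}W'$.

(C) Let $W\to\mathbf R^n$ be continuous and semialgebraic, with image covered by finitely many semialgebraic sets $B_i$. If the fibres over $B_i$ have $\operatorname{cd}\leq q_i$, then $\operatorname{cd}W\leq\max_i\{q_i+\dim_{\mathbf R}B_i\}$.

(D) If $W$ is an oriented manifold of real dimension $n$ and $W'$ is closed in $W$, then $H^q_c(W')\simeq H_{n-q}(W,W-W')$.

We also need a theorem of Hamm and Lê [HL].

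(E) If $W$ is a complex algebraic local complete intersection of pure dimension and $W'$ is a closed algebraic subset of codimension at least $n$, then the pair $(W,W-W')$ is $(n-1)$-connected.

## § 2. Ranks and annihilators of linear forms

We view $\alpha\in V^*$ as a linear form on $S_{de}$, and denote by $h(\alpha)$ the rank of the pairing
$$S_e\times S_{(d-1)e}\to\mathbf C,\qquad (p,q)\mapsto\alpha(pq).$$
Its two annihilators $U_\alpha\subseteq S_e$ and $U'_\alpha\subseteq S_{(d-1)e}$ have codimension $h(\alpha)$. Set
$$c:=(d-1)^m,\qquad\rho(\alpha):=h(\alpha)/c,$$
and let $C_\alpha\subseteq E$ be the critical locus of $\alpha\circ\Phi$. For $Y=\mathbf P^1$, such loci were estimated in [Sa] and [H].

**Proposition 2.1.** *With the above notations,*

(i) *For every $\rho$, the set $\{\alpha\in V^*\mid\rho(\alpha)=\rho\}$ has dimension at most $d^{2m}\rho$.*

(ii) *The codimension of $C_\alpha$ in $E$ is at least $N\rho(\alpha)$.*

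(iii) *If $h(\alpha)\leq e$, then $\alpha$ factors through $H^0(Z,L^d)$ for a subscheme $Z\subset Y$ of length at most $h(\alpha)$.*

The proof uses an estimate for products of subspaces. Set $s_j:=\dim S_j$.

**Lemma 2.2.** *If $U\subseteq S_a$ and $U'\subseteq S_b$ are subspaces, and $UU'\subseteq S_{a+b}$ is the span of the products, then*
$$\frac{\operatorname{codim}UU'}{s_{a+b}}\leq\frac{\operatorname{codim}U}{s_a}+\frac{\operatorname{codim}U'}{s_b}.$$

**Proof of Lemma 2.2.** For a monomial order, $\operatorname{in}(UU')\supseteq\operatorname{in}(U)\operatorname{in}(U')$. We may therefore assume that $U$ and $U'$ are spanned by monomials. For monomials $t^u\in S_a$ and $t^v\in S_b$, set
$$w(u,v):=\binom{a+b}{a}^{-1}\prod_{i=0}^m\binom{u_i+v_i}{u_i}.$$
By Vandermonde's identity, the sum of the $w(u,v)$ with $u+v$ fixed is $1$. Taking the coefficient of $x^b$ in $\prod_i(1-x)^{-u_i-1}$ gives
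$$\sum_vw(u,v)=\binom{a+b}{a}^{-1}\binom{a+b+m}{b}=\frac{s_{a+b}}{s_a},$$
and likewise $\sum_uw(u,v)=s_{a+b}/s_b$. If $t^{u+v}\notin UU'$, then $t^u\notin U$ or $t^v\notin U'$. Summing $w(u,v)$ over such pairs proves the lemma. $\square$

**Proof of Proposition 2.1.** A tangent vector at $\alpha$ to the locus where the rank equals $h(\alpha)$ vanishes on $U_\alpha U'_\alpha$, by the usual description of tangent spaces to determinantal varieties. As $s_{de}/s_e\leq d^m$ and $s_{de}/s_{(d-1)e}\leq d^m/c$, Lemma 2.2 bounds the dimension of the tangent space by $d^m(c+1)\rho(\alpha)$. Since $c+1\leq d^m$, this proves (i).

For (ii), to a subspace $J\subseteq S_{(d-1)e}$ of codimension $h:=h(\alpha)$ we associate the cone
$$C(J):=\{g\in S_e^N\mid \partial_if(g)\in J,\ \forall i\}.$$
The preimage of $C_\alpha$ in $S_e^N$ is $C(U'_\alpha)$, so it suffices to show that every $C(J)$ has codimension at least $Nh/c$. The function $\dim C(J)$ is upper semicontinuous on the Grassmannian and invariant under $GL_{m+1}$. By Borel's fixed point theorem, we may assume that $J$ is spanned by monomials and is stable under the operators $t_i\partial/\partial t_0$.

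Set $t_0=1$, and let $Q\subset\mathbf N^m$ be the set of exponents of the $h$ monomials outside $J$. It is stable under decreasing a coordinate. Dividing the coordinates by $d-1$ and rounding down therefore maps $Q$ to
$$Q':=\{u\in\mathbf N^m\mid (d-1)u\in Q\},$$
with fibres of size at most $c$. Hence $\#Q'\geq h/c$.

Write $g=\sum_{|u|\leq e}g_ut^u$ with $g_u\in\mathbf C^N$, and give the weight $\sum_ju_j^2$ to the coordinates of $g_u$. (Quadratic weights are also used in [BrS], for sums of powers.) For $u\in Q'$, the coefficient of $t^{(d-1)u}$ in $\partial_if(g)$ vanishes on $C(J)$. By strict convexity of the weight, its part of lowest weight is $\partial_if(g_u)$. The cone $C(J)$ thus degenerates to a cone of the same dimension on which $\partial_if(g_u)=0$ for all $i$ and all $u\in Q'$. As $X$ is smooth, these equations force $g_u=0$ for $u\in Q'$, and (ii) follows.

For (iii) we argue as in [BB]. Let $H$ be the Hilbert function of $S/(U_\alpha)$, so that $H(e)=h\leq e$. If $j\geq e$ and $H(j)\leq j$, Macaulay's theorem gives $H(j+1)\leq H(j)$. In case of equality, Gotzmann's persistence theorem shows that $H$ is constant from $j$ on (see [BH, 4.2 and 4.3]). Hence $H$ is constant from $e+h$ on, and $U_\alpha$ defines a finite scheme $Z$ of length $H(de)\leq h$.

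As $Z$ imposes independent conditions on $S_{de}$, its ideal agrees in this degree with $(U_\alpha)$, on which $\alpha$ vanishes. Finally $Z\subset Y$, because $U_\alpha$ contains the forms of degree $e$ that vanish on $Y$. $\square$

## § 3. Vanishing of cohomology with compact supports

The set $\{\operatorname{Re}\varphi\geq0\}$ will play the role of an exponential sum with phase $\varphi$. Orthogonality of characters is replaced by the fact that a closed half-space has $\operatorname{cd}=-\infty$. This is the mechanism of the Fourier–Sato transform, and a topological counterpart of the method of [BS].

**Lemma 3.1.** *Let $\varphi$ be a polynomial of degree at most $d$ on $E$, whose part of degree $d$ has a critical locus of codimension $b$. If $W\subseteq E$ is defined by polynomials of degrees less than $d$, then*
$$\operatorname{cd}\{g\in W\mid\operatorname{Re}\varphi(g)\geq0\}\leq2D-b.$$

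**Proof.** We may assume that $b>0$. Suppose first that $W=E$. By Bertini's theorem, the leading form of $\varphi$ is nonsingular on a general subspace $E_0$ of dimension $b$. Applying (C) to $E\to E/E_0$, it suffices to prove that $\operatorname{cd}\{\operatorname{Re}\varphi\geq0\}\leq b$ for a polynomial $\varphi$ on $\mathbf C^b$ with nonsingular leading form of degree $d$.

This case is classical (see [Br]). The norm of the gradient of $\varphi$ tends to infinity, so there are finitely many critical points and Morse theory applies to $\operatorname{Re}\varphi$. For small $\varepsilon>0$, the inclusion $\{\operatorname{Re}\varphi\leq-\varepsilon\}\subset\{\operatorname{Re}\varphi<0\}$ is a homotopy equivalence. Near each critical point with $\operatorname{Re}\varphi\geq0$, add to $\varphi$ a small general linear form multiplied by a cutoff function. The critical points so obtained are nondegenerate and lie where the function is holomorphic, hence have index $b$. Therefore $H_j(\mathbf C^b,\{\operatorname{Re}\varphi<0\})=0$ for $j\neq b$, and (D) gives the claim.

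In general, let $\psi_1,\ldots,\psi_s$ be the equations of $W$, and set
$$\Omega:=\Big\{(g,\beta)\in E\times\mathbf C^s\ \Big|\ \operatorname{Re}\Big(\varphi(g)+\sum_j\beta_j\psi_j(g)\Big)\geq0\Big\}.$$
Projecting to $\mathbf C^s$, the first case gives $\operatorname{cd}\Omega\leq2D-b+2s$. The fibre of $\Omega$ over $g\notin W$ is a closed half-space. The part of $\Omega$ over $W$ is the product of $\mathbf C^s$ with the set in the statement. We conclude by (A), (B) and (C). $\square$

**Proposition 3.2.** *The cone $M$ has the following properties.*

(i) *If $W\subseteq E$ has codimension $w$ and is defined by forms of positive degrees less than $d$, then $\dim(W\cap M)\leq D-R-w/2$. In particular, $M$ is a complete intersection of pure dimension $D-R$.*

(ii) *$M^\circ$ is nonempty, connected and simply connected.*

(iii) *The set $\Sigma$ of points of $M^\circ$ where $\Phi$ is not a submersion has codimension at least $2e+2$ in $M$.*

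**Proof.** Consider
$$\mathcal Z_W:=\{(g,\alpha)\in W\times V^*\mid\operatorname{Re}\alpha(\Phi(g))\geq0\}.$$
Its fibre over $g$ is $V^*$ if $g\in M$, and a closed half-space otherwise. Hence $\operatorname{cd}\mathcal Z_W=2\dim(W\cap M)+2R$. By (A), 3.1 and 2.1 (ii), its fibre over a form $\alpha$ with $\rho(\alpha)=\rho$ satisfies
$$\operatorname{cd}\leq\min\{2D-2w,\ 2D-N\rho\}\leq2D-w-N\rho/2.$$
By 2.1 (i), these forms fill a set of real dimension at most $2d^{2m}\rho\leq N\rho/2$. Thus $\operatorname{cd}\mathcal Z_W\leq2D-w$, which is the inequality in (i). Taking $W=E$ gives the last assertion of (i).

The closed subset $M-M^\circ$ is the union over $y\in Y$ of the sets $\{g\in M\mid g(y)=0\}$. By (i) its codimension is at least $N/2-r\geq3$. As $M$ is contractible, (ii) follows from (E).

If $g\in\Sigma$, then $g\in C_\alpha$ for some $\alpha\neq0$. Suppose that $h(\alpha)\leq e$, and let $Z$ be given by 2.1 (iii). The sections $\partial_if(g)$ have no common zero on $Y$, and $H^0(Y,L)\to H^0(Z,L)$ is onto. So the image of $d_g\Phi$ maps onto $H^0(Z,L^d)$, which forces $\alpha=0$. Therefore $h(\alpha)\geq e+1$.

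By (i), applied to $W=C_\alpha$, and by 2.1, the union of the $C_\alpha\cap M$ with $h(\alpha)=h$ has codimension in $M$ at least
$$(N/2-d^{2m})\,h/c\geq2h.$$
This proves (iii). $\square$

**Proposition 3.3.** *There exists a closed semialgebraic subset $\Lambda\subset\mathbf C^N$, stable under $\mathbf C^*$, such that*

(i) *$\dim_{\mathbf R}\Lambda=N+1$ and $\Lambda\cap f^{-1}(0)=\{0\}$.*

(ii) *The inclusion $\widetilde X\subset\mathbf C^N-\Lambda$ is a homotopy equivalence.*

(iii) *If $(A,\mathfrak n)$ is a local $\mathbf C$-algebra of finite dimension, $\beta$ a nonzero linear form on $A$ and $a\in\mathbf R$, then*
$$\operatorname{cd}\{\gamma\in A^N\mid\bar\gamma\notin\Lambda,\ \operatorname{Re}\beta(f(\gamma))\geq a\}=-\infty,$$
*where $\bar\gamma\in\mathbf C^N$ is the class of $\gamma$ modulo $\mathfrak n$.*

**Proof.** Set $P:=\mathbf P^{N-1}$, and let $X_0\subset P$ be the Fermat hypersurface of degree $d$. By Pham's theorem [P], the variety $\{\sum z_i^d=1\}$ retracts by deformation onto its subset where all the $z_i^d$ are real and nonnegative. Dividing by the $d$-th roots of unity gives a compact semialgebraic set $K_0\subset P-X_0$ of real dimension $N-1$, whose inclusion is a homotopy equivalence.

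Smooth hypersurfaces of degree $d$ form a connected family, so some diffeomorphism $\psi$ of $P$ maps $X_0$ onto $X$. Embed $P$ as a real algebraic submanifold of a Euclidean space. Approximate $\psi$ in the $C^1$ topology by a polynomial map, and compose with the nearest point retraction onto $P$. This yields a semialgebraic diffeomorphism $\psi'$ such that $\psi'|_{K_0}$ and $\psi|_{K_0}$ are homotopic as maps to $P-X$. Hence the inclusion of $K:=\psi'(K_0)$ in $P-X$ is a homotopy equivalence. The affine cone $\Lambda$ over $K$ satisfies (i).

Let $O$ be a small open tubular neighbourhood of $X$, disjoint from $K$. By Alexander–Lefschetz duality,
$$H_j(P-K,O)\simeq H^{2N-2-j}(P-O,K)=0.$$
Both $X$ and $P-K$ are simply connected, so $X\subset P-K$ is a homotopy equivalence. Passing to the tautological $\mathbf C^*$-bundles gives (ii).

For (iii), assume first that $\beta(\mathfrak n)\neq0$. Let $j\geq1$ be maximal with $\beta(\mathfrak n^j)\neq0$, and choose $\eta\in\mathfrak n^j$ with $\beta(\eta)\neq0$. For $v\in\mathbf C^N$,
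$$\beta(f(\gamma+\eta v))=\beta(f(\gamma))+\beta(\eta)\sum_i\partial_if(\bar\gamma)v_i.$$
If $\bar\gamma\notin\Lambda$, then $\bar\gamma\neq0$ and this affine function of $v$ is not constant. The nonempty fibres of our set over $A^N/\eta\mathbf C^N$ are thus closed half-spaces, and (C) applies.

If $\beta(\mathfrak n)=0$, rescaling reduces us to showing that
$$\Theta_a:=\{z\in\mathbf C^N-\Lambda\mid\operatorname{Re}f(z)\geq a\}$$
has $\operatorname{cd}=-\infty$. Set $F:=f^{-1}(1)$. It is a covering space of $P-X$, so $F\cap\Lambda\subset F$ is a homotopy equivalence. Over any convex subset of $\mathbf C^*$, the map $(z,w)\mapsto w^{1/d}z$ trivializes $f$, compatibly with $\Lambda$. It follows that $\Theta_a$ for $a>0$, and $\Theta_a-\Theta_0$ for $a<0$, have a factor $[0,\infty)$. By (A) and (B), only the case $a=0$ remains.

The set $T:=\{z\neq0\mid\operatorname{Re}f(z)\geq0\}$ is a manifold with boundary, whose interior is the product of $F$ and an open half-plane. The set $T\cap\Lambda$ is the product of $F\cap\Lambda$ and the contractible set $\{w\neq0\mid\operatorname{Re}w\geq0\}$. Hence $T\cap\Lambda\subset T$ is a homotopy equivalence. The same holds for the traces $T'_1\subset T_1$ of these sets on the unit sphere, which are compact. Therefore $H^*_c(T_1-T_1')=0$. As $\Theta_0\simeq(T_1-T_1')\times\mathbf R$, the proof is complete. $\square$

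## § 4. Comparison with continuous maps

**Notation.** We fix $\Lambda$ as in 3.3, and set
$$k:=\Big\lfloor\frac e{2c+1}\Big\rfloor,\qquad\delta:=(k+1)(N-2r-2),\qquad\nu:=N-2r-2-4d^{2m}.$$
As $2r+2\leq d^{2m}$, one has $\nu\geq d^{2m}\geq(c+1)^2\geq2c+2$. Also $e\geq5(c+1)^2\geq(2c+1)(2c+4)$, so that $k\geq2c+4$. Since $(2c+1)k\geq e-2c$, we get
$$\delta>k\nu\geq e+4.\tag{$*$}$$

Embed $Y$ as a real algebraic subset of a Euclidean space. Let $\Gamma_0\subset\Gamma$ be the real span of the sections $pg$, where $g\in E$ and $p$ is a real polynomial function on $Y$. It is dense in $\Gamma$ by the Stone–Weierstrass theorem. We call *admissible* a real subspace $G\subset\Gamma_0$ of finite dimension that contains $E$.

For $g\in G$, set $Y_g:=\{y\in Y\mid g(y)\in\Lambda\}$, and
$$G^\circ:=\{g\in G\mid Y_g=\emptyset\}.$$
This is an open subset of $G$, and $M\cap E^\circ=M^\circ$ by 3.3 (i).

We will use a variant of the truncated resolutions of [V] and [Mo]. Let $G^\sharp$ be the set of pairs $(g,\mu)$, where $g\in G$ and $\mu$ is a nonnegative measure, possibly zero, supported on at most $k$ points of $Y_g$. We identify $\mu$ with its moments of order at most $2k$, which determine it. Then $G^\sharp$ is a closed semialgebraic set, as it is the image under a proper semialgebraic map of
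$$\{(g,y,\tau)\in G\times Y^k\times[0,\infty)^k\mid\tau_i=0\text{ or }y_i\in Y_g,\ \forall i\}.$$
For a semialgebraic set $T$ over $G$, we write $T^\circ$ and $T^\sharp$ for its fibre products with $G^\circ$ and $G^\sharp$. Note that $T^\circ$ is an open subset of $T^\sharp$.

**Lemma 4.0.** *Let $G$ be admissible and $B:=\{g\in G\mid\#Y_g>k\}$.*

(i) *The fibre of $G^\sharp$ over $g\notin G^\circ\cup B$ is $[0,\infty)^j$ for some $j\geq1$.*

(ii) *$\dim_{\mathbf R}B^\sharp\leq\dim_{\mathbf R}G-\delta-1$.*

(iii) *If $G=E$, then $\dim_{\mathbf R}(B\cap M)^\sharp\leq2(D-R)-\delta-1$.*

(iv) *If $T\subseteq G-G^\circ$ is locally closed and semialgebraic, then $\operatorname{cd}T^\sharp\leq\dim_{\mathbf R}G-\delta-1$.*

**Proof.** Statement (i) holds with $j=\#Y_g$. A point of $B^\sharp$ is specified by $g$, by $k+1$ distinct points of $Y_g$ and by $k$ masses. The points and the masses depend on $2r(k+1)+k$ real parameters.

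Fix the points. As $E$ maps onto the sum of the fibres of $L^{\oplus N}$ at these points, $g$ lies in a set of real codimension $(k+1)(N-1)$ in $G$. This gives (ii). If moreover $g\in M$, then $g$ vanishes at these points, so by 3.2 (i) it lies in a set of real codimension at least $(k+1)N$ in $M$. This gives (iii). For (iv), apply (C) to $T^\sharp\to G$, after dividing $B$ according to the dimension of the fibres, and use (i) and (ii). $\square$

The next statement is a form of the theorem of Aumonier [A1]. We include a short proof.

**Proposition 4.1.** *The inclusion $E^\circ\subset\Gamma(\mathbf C^N-\Lambda)$ induces isomorphisms on $H_i$ for $i\leq e+1$.*

**Proof.** Let $G$ be admissible, $\lambda$ a nonzero real linear form on $G$ that vanishes on $E$, and $T:=\{\lambda\geq0\}\subset G$. Fix $\mu$, and the values of $g$ on the support of $\mu$. As $E$ maps onto the space of these values, $\lambda$ is not constant on the affine subspace of $G$ they define. Applying (C) twice gives $\operatorname{cd}T^\sharp=-\infty$.

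By (B) and 4.0 (iv), $\operatorname{cd}T^\circ\leq\dim_{\mathbf R}G-\delta$. Hence, by (D),
$$H_j(G^\circ,G^\circ\cap\{\lambda<0\})=0\quad\text{for }j<\delta.$$
We may replace $\lambda<0$ by $\lambda\leq0$, since a manifold with boundary is homotopy equivalent to its interior. The same applies to $-\lambda$, and the Mayer–Vietoris sequence gives $H_j(G^\circ,(\ker\lambda)^\circ)=0$ for $j<\delta$. By induction on the dimension of $G$, we obtain $H_j(G^\circ,E^\circ)=0$ for $j<\delta$.

Now $\Gamma(\mathbf C^N-\Lambda)$ is open in $\Gamma$ and $\Gamma_0$ is dense. Its homology is therefore the direct limit of the homologies of the $G^\circ$: after subdivision, a singular chain can be deformed to a chain of affine simplices with vertices in $\Gamma_0$ (see [Pa]). We conclude by $(*)$. $\square$

**Proposition 4.2.** *Let $0\neq\alpha\in V^*$ and $T_\alpha:=\{g\in E\mid\operatorname{Re}\alpha(\Phi(g))\geq0\}$. Then*
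$$\operatorname{cd}T_\alpha^\sharp+2d^{2m}\rho(\alpha)\leq2D-k\nu.$$

**Proof.** Set $\rho:=\rho(\alpha)$, and assume first that $\rho>2k$. The measure $\mu$ depends on at most $k(2r+1)$ real parameters, and the values of $g$ on its support on at most $k(N+1)$. Once these are fixed, $g$ runs over the trace of $T_\alpha$ on an affine subspace of $E$. By 3.1 and 2.1 (ii), this trace has $\operatorname{cd}\leq2D-N\rho$. Hence, by (C),
$$\operatorname{cd}T_\alpha^\sharp+2d^{2m}\rho\leq2D+k(N+2r+2)-(N-2d^{2m})\rho\leq2D-k\nu.$$

Assume now that $\rho\leq2k$, so that $h(\alpha)+k\leq(2c+1)k\leq e$. Let $Z$ be given by 2.1 (iii). Choose a point $x$ of $Z$ where the component of $\alpha$ is not zero. After trivializing $L$ near $x$, this component is a nonzero linear form $\beta$ on $A:=\mathcal O_{Z,x}$.

Let $\Omega$ be the open subset of $T_\alpha^\sharp$ where $g(x)\notin\Lambda$, and consider its fibre over a measure $\mu$. It is empty if $x$ is in the support of $\mu$. Otherwise, write the union of $Z$ and this support as $\operatorname{Spec}A\sqcup Z'$. This scheme has length at most $e$, so the map
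$$E\to A^N\times H^0(Z',L)^N$$
is onto. All the conditions on $g$ depend only on its image. When the second component is fixed, the first runs over the empty set or over one of the sets in 3.3 (iii). It follows from (A) and (C) that $\operatorname{cd}\Omega=-\infty$.

The complement of $\Omega$ in $T_\alpha^\sharp$ lies over $E-E^\circ$. By (B) and 4.0 (iv), $\operatorname{cd}T_\alpha^\sharp\leq2D-\delta$. As $2d^{2m}\rho\leq4d^{2m}k\leq\delta-k\nu$, the result follows. $\square$

**Proposition 4.3.** *The inclusion $M^\circ\subset E^\circ$ induces isomorphisms on $H_i$ for $i\leq e+1$.*

**Proof.** Set
$$\mathcal Z:=\{(g,\alpha)\in E\times(V^*-\{0\})\mid\operatorname{Re}\alpha(\Phi(g))\geq0\}.$$
Projecting to $V^*$ and using 4.2 and 2.1 (i), we get $\operatorname{cd}\mathcal Z^\sharp\leq2D-k\nu$.

Next we project $\mathcal Z^\sharp-\mathcal Z^\circ$ to $E-E^\circ$. Its fibre over $g$ is the product of the fibres of $E^\sharp$ and of $\mathcal Z$. If $g\notin M$, the fibre of $\mathcal Z$ is a closed half-space with a boundary point removed, and has $\operatorname{cd}=1$. If $g\in M$, it has $\operatorname{cd}=2R$. By (C) and 4.0 (i), (ii) and (iii),
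$$\operatorname{cd}(\mathcal Z^\sharp-\mathcal Z^\circ)\leq2D-\delta.$$
From (B) and $(*)$ we deduce that $\operatorname{cd}\mathcal Z^\circ\leq2D-e-4$.

Set $E':=E^\circ-\Sigma$ and $M':=M^\circ-\Sigma$. By 3.2 (iii), the part of $\mathcal Z^\circ$ over $\Sigma$ has real dimension at most $2D-4e-4$. So the part over $E'$ also has $\operatorname{cd}\leq2D-e-4$. Its complement in the manifold $E'\times(V^*-\{0\})$ is
$$O:=\{(g,\alpha)\in E'\times V^*\mid\operatorname{Re}\alpha(\Phi(g))<0\},$$
and (D) gives
$$H_j(E'\times(V^*-\{0\}),O)=0\quad\text{for }j\leq2R+e+3.$$

Using a Hermitian product, identify $V$ with $V^*$ as real vector spaces by $v\mapsto-\langle\,\cdot\,,v\rangle$. The graph map $g\mapsto(g,\Phi(g))$ is then a section of the projection $O\to E'-M'$. The fibres of this projection are convex, so the section is a homotopy equivalence. The graph map $E'\to E'\times V$ is also one. By the five lemma, it induces isomorphisms
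$$H_j(E',E'-M')\longrightarrow H_j(E'\times V,E'\times(V-\{0\}))\quad\text{for }j\leq2R+e+1.$$

The map $\Phi$ is a submersion along $M'$, so the Thom classes of both pairs are pulled back from the generator of $H^{2R}(V,V-\{0\})$. By naturality of the cap product, the Thom isomorphisms turn the displayed map into the map $H_{j-2R}(M')\to H_{j-2R}(E')$ induced by the inclusion.

Finally, by 3.2, removing $\Sigma$ does not change homology in degrees at most $e+1$. This follows from (E) for $M^\circ$, and from (D) for $E^\circ$. $\square$

**Theorem 4.4.** *Let $Y\subseteq\mathbf P^m$ be a connected complex projective manifold of positive dimension, and $X\subset\mathbf P^{N-1}$ a smooth hypersurface of degree $d\geq2$. Assume that*

(1) $N\geq6d^{2m}$,

(2) $e\geq\max\{\operatorname{reg}(Y),5d^{2m}\}$.

*Then the inclusion $\operatorname{Hol}(Y,X;\mathcal O_Y(e))\subset\operatorname{Map}(Y,X;\mathcal O_Y(e))$ is $(e+1)$-connected. In particular, it induces isomorphisms on $\pi_i$ and $H_i$ for $i\leq e$.*

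**Proof.** Consider the square of inclusions
$$\begin{array}{ccc}M^\circ&\longrightarrow&\Gamma(\widetilde X)\\ \downarrow&&\downarrow\\ E^\circ&\longrightarrow&\Gamma(\mathbf C^N-\Lambda).\end{array}$$
The right map is a weak homotopy equivalence by 3.3 (ii). By 4.1 and 4.3, the top map therefore induces isomorphisms on $H_i$ for $i\leq e+1$.

As $\Lambda$ has real codimension $N-1$, its complement is $(N-3)$-connected. By obstruction theory, $\Gamma(\widetilde X)$ is then $(N-3-2r)$-connected, hence simply connected. So is $M^\circ$, by 3.2 (ii). Whitehead's theorem gives the conclusion. $\square$

Denote by $\operatorname{Hol}_e(Y,X)$ and $\operatorname{Map}_e(Y,X)$ the spaces of holomorphic and of continuous maps $u:Y\to X$ such that $c_1(u^*\mathcal O(1))=c_1(\mathcal O_Y(e))$ in $H^2(Y,\mathbf Z)$.

**Corollary 4.5.** *Under the hypotheses of 4.4, assume that $H^1(Y,\mathcal O_Y)=0$. Then*
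$$\operatorname{Hol}_e(Y,X)\subset\operatorname{Map}_e(Y,X)$$
*induces isomorphisms on $\pi_i$ and $H_i$ for $i\leq e$.*

*In particular, if $N\geq6d^{2r}$, the $i$-th Betti number of $\operatorname{Hol}_e(\mathbf P^r,X)$ equals that of $\operatorname{Map}_1(\mathbf P^r,X)$ for every $e\geq\max\{i,5d^{2r}\}$.*

**Proof.** The hypothesis implies that holomorphic line bundles on $Y$ are determined by their first Chern class, and that $H^1(Y,\mathbf Z)=0$. Thus $M^\circ\to\operatorname{Hol}_e(Y,X)$ is a principal bundle with group $\mathbf C^*$. Likewise $\Gamma(\widetilde X)\to\operatorname{Map}_e(Y,X)$ is a principal bundle under the group of continuous maps $Y\to\mathbf C^*$, and this group retracts by deformation onto the constants. The first claim follows from 4.4 and the homotopy exact sequences.

The endomorphism $(t_0^e:\cdots:t_r^e)$ of $\mathbf P^r$ pulls $\mathcal O(1)$ back to $\mathcal O(e)$ and is an isomorphism on rational cohomology. The homotopy groups of $\Gamma(\widetilde X)$ are computed by the obstruction spectral sequence, with terms $H^p(\mathbf P^r,\pi_q(\widetilde X))$. Composition with this endomorphism therefore induces isomorphisms on the rational homotopy groups of the section spaces. By the above bundles, the same is true of $\operatorname{Map}_1(\mathbf P^r,X)\to\operatorname{Map}_e(\mathbf P^r,X)$. These spaces are simply connected, so they have the same Betti numbers. The second claim now follows from the first, with $m=r$. $\square$
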